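\documentclass[onecolumn,11pt,journal]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm,cite}
\newtheorem{theorem}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\supp}{supp}
\newcommand{\Esq}{E_{\mathrm{sq}}}
\newcommand{\proj}[1]{|#1\rangle\langle #1|}

\begin{document}

\title{Generic Irreversibility of Mixed-State Entanglement with Applications in Distributed Measurement Simulation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the entanglement spent in simulating a joint quantum measurement, or more generally in preparing a bipartite mixed state, and ask whether it can be recovered. The standard single-letter converse for these tasks, the squashed entanglement, involves an auxiliary quantum register with no known dimension bound. We develop a single-letterization technique that replaces this register, at a suitable scale, by a measurement outcome. With it we prove that the squashed entanglement equals the entanglement cost only if it equals the single-copy entanglement of formation. It follows that every entangled state whose kernel has dimension at most two costs strictly more entanglement than the entanglement or secret key that can be distilled from it. This covers all entangled states of full rank and all mixed entangled states of two qubits, and the threshold two is sharp. We also determine all reversible states of a qubit and a system of any finite dimension. Finally, we show that the distributed simulation of a noisy non-separable measurement consumes strictly more entanglement than it delivers.
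\end{abstract}

\section{Introduction}

\IEEEPARstart{A}{quantum} measurement can be valued by what it delivers or by what it costs to simulate. Winter's measurement compression theorem \cite{winter} shows that for a single sender the two agree. With enough common randomness, the communication needed to simulate a measurement equals the information that it provides about a reference system. Wilde et al.\ \cite{whbh} extended the theorem to receivers with private randomness or quantum side information.

Atif, Heidari and Pradhan \cite{ahp} introduced the distributed problem, in which Alice and Bob measure separately and report to Eve. Later works added structured codes \cite{ap}, multiple links \cite{cps} and coding for computing \cite{hm}. Two issues left by \cite{ahp} motivate this paper. First, its protocols require a separable decomposition of the measurement. A non-separable measurement consumes entanglement, and one would like to know whether cost and yield again agree. Second, the converse in \cite{ahp} gathers the earlier copies of the source into an auxiliary quantum register, and the authors ask for a bound on its dimension. Without control of such a register it is hard to tell whether a converse is tight.

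Both issues lead to a basic problem of entanglement theory. For pure states, the entanglement cost $E_C$ equals the distillable entanglement $E_D$ \cite{bbps}. The same holds for mixtures of pure states that can be told apart locally without disturbance \cite{hhh}. Other mixed states have long been expected to be irreversible, meaning that $E_D<E_C$. Vidal and Cirac \cite{vc} gave the first example. Irreversibility was then proved for mixtures of two Bell states \cite{vdc}, for all undistillable entangled states \cite{yhhs}, and for further families \cite{cof}. Vollbrecht, Werner and Wolf \cite{vww} showed that it is generic within a symmetric family, in which only essentially pure states are reversible. There are also examples that stay irreversible under larger classes of operations \cite{wd,lr}, and related results for stricter error criteria \cite{rlbt}.

To our knowledge, it has remained open whether a generic entangled state is irreversible, even for two qubits. The obstacle is that $E_C$ is the regularization of the entanglement of formation $E_F$ \cite{hht}, which is not additive \cite{shor,hastings}. For example, the large gap between $E_F$ and $E_D$ for random states \cite{hlw} could in principle close after regularization.

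In this work, we show that regularization never closes this gap completely. Our contributions are the following.
\begin{itemize}
\item We prove that the squashed entanglement $\Esq$ \cite{cw} equals $E_C$ if and only if it equals $E_F$ (Theorem \ref{thm:main}). Hence $E_D=E_C$ if and only if $E_D=E_F$.
\item We prove that every entangled state whose kernel has dimension at most two is irreversible (Theorem \ref{thm:generic}). For a qubit and an arbitrary second system, we find all reversible states (Theorem \ref{thm:qubit}).
\item We apply these results to the distributed simulation of non-separable measurements (Theorem \ref{thm:meas}).
\end{itemize}
We do not bound the dimension of the auxiliary register in general. We show instead that there is always a scale, covering a constant fraction of the copies, at which the register can be replaced by a classical one. This is enough to characterize when the converse is tight.

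The paper is organized as follows. Section \ref{sec:prelim} fixes notation and lists the known results that we use. Section \ref{sec:results} states the results on states, which are proved in Sections \ref{sec:proof1} and \ref{sec:proof2}. Section \ref{sec:meas} treats distributed measurements, and Section \ref{sec:concl} concludes.

\section{Preliminaries}\label{sec:prelim}

\noindent\textbf{Notation:} All systems are finite dimensional and logarithms are to base two. We put $d=\dim A\cdot\dim B$. A unit vector and its projector are denoted by the same letter. We write $S$ for von Neumann entropy, $h_2$ for binary entropy, and $I(\cdot\,;\cdot|\cdot)$ for conditional mutual information. For a pure state on four systems $WXYZ$,
\begin{equation}\label{eq:dual}
S(W|X)=-S(W|YZ),\qquad I(W;X|Y)=I(W;X|Z).
\end{equation}

\begin{definition}
The entanglement of formation and the squashed entanglement of $\rho_{AB}$ are
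\[
E_F(\rho)=\min\sum_j p_j S(A)_{\psi_j},\qquad
\Esq(\rho)=\tfrac12\inf I(A;B|Q).
\]
The minimum is over pure-state decompositions $\rho=\sum_jp_j\psi_j$. The infimum is over extensions $\rho_{ABQ}$ of $\rho_{AB}$.
\end{definition}

The entanglement cost $E_C(\rho)$ is the least rate of ebits from which $\rho^{\otimes n}$ can be prepared with vanishing error by local operations and classical communication (LOCC). The quantities $E_D(\rho)$ and $K_D(\rho)$ are the largest rates at which ebits and secret key can be distilled from $\rho^{\otimes n}$. It is known \cite{hht,cw,key} that
\begin{equation}\label{eq:chain}
E_D\le K_D\le \Esq\le E_C\le E_F,\qquad E_C(\rho)=\lim_{n\to\infty}\tfrac1nE_F(\rho^{\otimes n}).
\end{equation}
Both $E_F$ and $\Esq$ are convex, continuous, and non-increasing on average under LOCC, and $E_F$ is subadditive on tensor products \cite{bdsw,nielsen,cw,af}. We also use the following three results.

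\medskip
\noindent\textbf{Continuity} \cite{af,wintercont}\textbf{:} If two states on $ZQ$ satisfy $\frac12\|\omega-\omega'\|_1\le t\le1$, then
\begin{equation}\label{eq:afw}
|S(Z|Q)_\omega-S(Z|Q)_{\omega'}|\le 2t\log\dim Z+(1+t)\,h_2\Big(\frac{t}{1+t}\Big).
\end{equation}

\noindent\textbf{Recovery} \cite{fr}\textbf{:} For every state $\omega_{XYZ}$ there is a channel $\mathcal R:Y\to YZ$ such that
\[
\big\|\sqrt{\omega}\,\sqrt{\mathcal R(\omega_{XY})}\big\|_1\ge2^{-I(X;Z|Y)/2}.
\]

\noindent\textbf{Markov states} \cite{hjpw}\textbf{:} If $I(X;Z|Y)_\omega=0$, then there is a decomposition $Y=\bigoplus_kY_k^L\otimes Y_k^R$ for which $\omega=\bigoplus_kq_k\,\tau^k_{XY_k^L}\otimes\theta^k_{Y_k^RZ}$, where $(q_k)$ is a probability distribution and $\tau^k,\theta^k$ are states.

\section{Irreversibility of Entanglement Manipulation}\label{sec:results}

\begin{definition}
A state $\rho_{AB}$ is \emph{reversible} if $E_D(\rho)=E_C(\rho)$, and \emph{irreversible} otherwise.
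\end{definition}

For a state $\omega$ on $A^nB^n$, let $\bar\omega=\frac1n\sum_i\omega_{A_iB_i}$ be its average marginal. The following theorem is proved in Section \ref{sec:proof1}.

\begin{theorem}\label{thm:main}
Fix $A$ and $B$. For every $\epsilon>0$ there is $\delta>0$ such that, for all $n$ and all states $\omega$ on $A^nB^n$,
\begin{equation}\label{eq:main}
\tfrac1nE_F(\omega)\le\Esq(\bar\omega)+\delta
\quad\Longrightarrow\quad
E_F(\bar\omega)\le\Esq(\bar\omega)+\epsilon.
\end{equation}
In particular, $\Esq(\rho)=E_C(\rho)$ if and only if $\Esq(\rho)=E_F(\rho)$.
\end{theorem}

\begin{remark}
By \eqref{eq:chain}, $\rho$ is reversible if and only if $E_D(\rho)=E_F(\rho)$. So any upper bound on $E_D$ that lies strictly below the single-copy quantity $E_F$ proves irreversibility. The same holds with $K_D$ in place of $E_D$.
\end{remark}

The next two theorems are proved in Section \ref{sec:proof2}.

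\begin{theorem}\label{thm:generic}
If $\rho_{AB}$ is entangled and $\dim\ker\rho\le2$, then
\[
E_D(\rho)\le K_D(\rho)\le\Esq(\rho)<E_C(\rho).
\]
In particular, all entangled states of full rank, and all mixed entangled states of two qubits, are irreversible.
\end{theorem}

\begin{theorem}\label{thm:qubit}
Let $\dim A=2$. The following are equivalent.
\begin{enumerate}
\item[(a)] $\rho_{AB}$ is reversible.
\item[(b)] $K_D(\rho)=E_C(\rho)$.
\item[(c)] $\Esq(\rho)=E_C(\rho)$.
\item[(d)] There is an orthogonal decomposition $B=B_0\oplus\dots\oplus B_s$ such that $\rho$ is a mixture of a separable state on $A\otimes B_0$ and one pure state on each $A\otimes B_i$, $i\ge1$. Zero weights and $B_0=0$ are allowed.
\end{enumerate}
\end{theorem}

\begin{example}
The threshold in Theorem \ref{thm:generic} cannot be raised. For two qubits, a pure entangled state is reversible and has a kernel of dimension three. For $d>4$, let $P$ and $P'$ be rank-two projectors on $A$ and $B$, and let $\Phi$ be an ebit in the range of $P\otimes P'$. The state
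\[
\rho=\frac12\,\Phi+\frac12\,\frac{I-P\otimes P'}{d-4}
\]
has a kernel of dimension three. Its second term is separable, so $E_F(\rho)\le\frac12$. Measuring $P$ and $P'$ identifies the first term without disturbing it, so $E_D(\rho)\ge\frac12$. Thus $\rho$ is entangled and reversible.
\end{example}

Theorem \ref{thm:main} involves only average marginals. The gap therefore persists under the symbol-wise criterion of rate-distortion theory.

\begin{corollary}\label{cor:symbol}
If $\Esq(\rho)<E_F(\rho)$, there is $c>0$ with the following property. Whenever LOCC protocols turn $nR+o(n)$ ebits into states $\omega_n$ with $\bar\omega_n\to\rho$, we have $R\ge\Esq(\rho)+c$.
\end{corollary}

\begin{proof}
Take $\epsilon=\frac12(E_F(\rho)-\Esq(\rho))$ and let $c$ be the corresponding $\delta$. By continuity, the conclusion of \eqref{eq:main} fails for $\omega_n$ when $n$ is large. Hence $nR+o(n)\ge E_F(\omega_n)>n(\Esq(\bar\omega_n)+c)$.
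\end{proof}

\begin{remark}
The same bound holds if the protocols use a catalyst whose marginal is returned unchanged, even when it becomes correlated with the output. Indeed, one can prepare the catalyst once and run the protocol many times. This leaves the average marginal unchanged and makes the cost of the catalyst negligible.
\end{remark}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof1}

There are two difficulties. The chain rule produces quantum conditioning registers, whereas $E_F$ is defined through classical ones. Moreover, classical conditioning leaves mixed states in general, whereas $E_F$ requires pure ones. We address these with two lemmas, both proved in the Appendix.

The first lemma uses the conditioning argument of Brand\~ao and Harrow \cite{bh}, in a form close to results on quantum Darwinism \cite{bph,qr}.

\begin{lem}\label{lem:measure}
Let $J$ be classical and $\dim Z=d$. For every state on $JZQ_1\cdots Q_k$ there is a measurement of $Q_1\cdots Q_k$ in an orthonormal basis, depending on $J$, whose outcome $Y$ satisfies
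\[
I(Z;Y|J)\ge\min_r I(Z;Q_r|J)-\gamma_k .
\]
Here $\gamma_k$ depends only on $d$ and $k$, and $\gamma_k\to0$ as $k\to\infty$.
\end{lem}

\begin{lem}\label{lem:markov}
Fix $A$ and $B$. For every $\epsilon>0$ there is $\theta>0$ such that every pure state $\phi_{ABA'B'}$, with $A'$ and $B'$ of any dimension, satisfies
\[
I(A;B'|B)+I(B;A'|A)\le\theta\quad\Longrightarrow\quad E_F(\phi_{AB})\le\tfrac12I(A;B)_\phi+\epsilon .
\]
\end{lem}

The main step is the following single-letterization.

\begin{proposition}\label{prop:single}
Fix $A$ and $B$. For every $\eta>0$ there is $\delta>0$ with the following property. Suppose that $\frac1nE_F(\omega)\le e+\delta$, where $e=\Esq(\bar\omega)$. Then there is an ensemble $\{p_x,\phi^x_{ABA'B'}\}$ of pure states, with classical label $X$, such that $\sum_xp_x\phi^x_{AB}=\bar\omega$ and
\begin{equation}\label{eq:twosided}
I(A;BB'|X)\le2e+\eta,\qquad I(AA';B|X)\le2e+\eta .
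\end{equation}
\end{proposition}

\subsection{Proof of Proposition \ref{prop:single}}

Choose positive integers $k$ and $L$ with $\gamma_k+(2\log d)/L\le\eta/2$, and put
\[
K=(2k)^{L+1},\qquad \delta=\frac{\eta}{8K}.
\]
Replacing $\omega$ by $\omega^{\otimes K}$ preserves $\bar\omega$ and, by subadditivity, the hypothesis. So we may assume that $K$ divides $n$.

Take a pure-state decomposition of $\omega$ that attains $E_F(\omega)$, and apply a uniformly random permutation to the $n$ pairs. Let the classical register $J$ record both the member of the decomposition and the permutation. Given $J$, the state of $A^nB^n$ is pure, and
\[
S(A^n|J)=S(B^n|J)=E_F(\omega).
\]
Each pair $Z_i=A_iB_i$ has marginal $\bar\omega$, and permuting the pairs only relabels $J$. Hence, for $T\subseteq\{2,\dots,n\}$, the quantities
\[
f(m)=S(A_1|JA_T),\qquad g(m)=S(B_1|JB_T),\qquad u(m)=I(Z_1;Z_T|J)
\]
depend only on $m=|T|$. We write $T^c=\{2,\dots,n\}\setminus T$.

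\medskip
\noindent\textbf{Step 1: The converse is nearly tight at most positions}\\
This step is the usual chain-rule argument for squashed entanglement \cite{cw,kw}. By \eqref{eq:dual}, $S(A_1|JA_{T^c})=-S(A_1|JA_TB^n)$. Since $JA_T$ is an extension of the first pair,
\[
f(m)+f(n-1-m)=I(A_1;B^n|JA_T)\ge I(A_1;B_1|JA_T)\ge2e .
\]
The same holds for $g$. Thus both brackets in
\[
\xi(m)=\big[f(m)+f(n-1-m)-2e\big]+\big[g(m)+g(n-1-m)-2e\big]
\]
are non-negative. The chain rule gives $\sum_{m=0}^{n-1}f(m)=\sum_{m=0}^{n-1}g(m)=E_F(\omega)$. Therefore
\begin{equation}\label{eq:excess}
\sum_{m=0}^{n-1}\xi(m)=4E_F(\omega)-4ne\le4n\delta .
\end{equation}

\noindent\textbf{Step 2: Choosing the scale}\\
The function $u$ is non-decreasing, with values in $[0,2\log d]$. Consider the integers $l_t=(2k)^tn/K$ for $t=0,\dots,L$. They are all at most $n/2$. For some $t<L$, the integer $l=l_t$ satisfies
\begin{equation}\label{eq:plateau}
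u(2kl)-u(l)\le\frac{2\log d}{L}.
\end{equation}
The interval $[kl,2kl]$ contains more than $n/K$ integers. By \eqref{eq:excess}, one of them, which we call $m$, satisfies
\begin{equation}\label{eq:goodm}
\xi(m)\le4K\delta=\eta/2 .
\end{equation}

\noindent\textbf{Step 3: Measuring the auxiliary register}\\
Fix $T$ with $|T|=m$, and choose disjoint subsets $T_1,\dots,T_k\subseteq T$ of size $l$. Apply Lemma \ref{lem:measure} with $Z=Z_1$ and $Q_r=Z_{T_r}$, and measure the rest of $Z_T$ in any orthonormal basis. Let $Y$ be the full outcome. By \eqref{eq:plateau} and the choice of $k$ and $L$,
\[
I(Z_1;Y|J)\ge u(l)-\gamma_k\ge u(m)-\eta/2 .
\]
So measuring $Z_T$ loses little information about $Z_1$. It then loses little information about $A_1$ as well. To see this, implement the measurement by an isometry $Z_T\to YY'$ controlled by $J$. Then
\begin{align*}
S(A_1|JY)-S(A_1|JZ_T)&=I(A_1;Y'|JY)\\
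&\le I(Z_1;Y'|JY)=u(m)-I(Z_1;Y|J)\le\eta/2 .
\end{align*}
Strong subadditivity gives $S(A_1|JZ_T)\le f(m)$. The same argument applies to $B_1$, with the same measurement. Hence
\begin{equation}\label{eq:measured}
S(A_1|JY)\le f(m)+\eta/2,\qquad S(B_1|JY)\le g(m)+\eta/2 .
\end{equation}

\noindent\textbf{Step 4: The single-letter ensemble}\\
Put $X=(J,Y)$, $A=A_1$, $B=B_1$, $A'=A_{T^c}$ and $B'=B_{T^c}$. All of $Z_T$ was measured in an orthonormal basis, so the state of $ABA'B'$ given $X$ is pure. The measurement does not change the joint marginal of $J$ and the other pairs. In particular, the average state of $AB$ is $\bar\omega$, and
\[
S(A|A'X)\le S(A_1|JA_{T^c})=f(n-1-m).
\]
Using \eqref{eq:dual}, \eqref{eq:measured} and \eqref{eq:goodm}, we obtain
\[
I(A;BB'|X)=S(A|X)+S(A|A'X)\le f(m)+f(n-1-m)+\eta/2\le2e+\eta .
\]
The second inequality in \eqref{eq:twosided} follows in the same way, with $g$ in place of $f$. \hfill$\square$

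\subsection{Completion of the Proof}

Given $\epsilon$, let $\theta$ be the constant of Lemma \ref{lem:markov} for $\epsilon/3$. Choose $\eta>0$ so that $\eta/2\le\epsilon/3$ and $(2\eta/\theta)\log d\le\epsilon/3$. Take $\delta$ from Proposition \ref{prop:single}, and suppose that $\omega$ satisfies the hypothesis of \eqref{eq:main}.

The label $X$ of the resulting ensemble is an extension of $\bar\omega$, so $I(A;B|X)\ge2e$. Subtracting this from \eqref{eq:twosided} gives
\[
I(A;B'|BX)+I(B;A'|AX)\le2\eta .
\]
By Markov's inequality, $\phi^x$ satisfies the hypothesis of Lemma \ref{lem:markov} except with probability at most $2\eta/\theta$. For the exceptional $x$ we use $E_F\le\log d$. Convexity of $E_F$ and \eqref{eq:twosided} now give
\[
E_F(\bar\omega)\le\sum_xp_xE_F(\phi^x_{AB})
\le\tfrac12I(A;B|X)+\frac\epsilon3+\frac{2\eta}{\theta}\log d\le e+\epsilon .
\]
This proves \eqref{eq:main}.

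If $E_C(\rho)=\Esq(\rho)$, then for each $\delta>0$ the hypothesis of \eqref{eq:main} holds for $\omega=\rho^{\otimes n}$ with $n$ large. Hence $E_F(\rho)=\Esq(\rho)$. The reverse implication follows from \eqref{eq:chain}. \hfill$\square$

\section{Proof of Theorems \ref{thm:generic} and \ref{thm:qubit}}\label{sec:proof2}

By Theorem \ref{thm:main}, it remains to study the equality $\Esq=E_F$. We perturb one member of an optimal decomposition and compare terms of order $\nu\log(1/\nu)$. Such entropic singularities were used for channel capacities in \cite{siddhu}.

\begin{proposition}\label{prop:support}
Suppose that $\Esq(\rho)=E_F(\rho)$. Let $\psi$ have positive weight in a decomposition attaining $E_F(\rho)$, and let $P$ and $P'$ project onto the supports of $\psi_A$ and $\psi_B$. Then every vector $\chi\in\supp\rho$ orthogonal to $\psi$ satisfies
\begin{equation}\label{eq:support}
\|(P\otimes P')\chi\|\le\|(P^\perp\otimes P'^\perp)\chi\| .
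\end{equation}
\end{proposition}

\begin{proof}
Normalize $\chi$. For small $\nu>0$, consider the mixed state $\tau_\nu=(1-\nu)\psi+\nu\chi$. Its entropy is $h_2(\nu)=\nu\log(1/\nu)+O(\nu)$. Put $a=\Tr P^\perp\chi_A$ and $b=\Tr P'^\perp\chi_B$.

Pinching by $\{P,P^\perp\}$ does not decrease entropy. With $S(G)=-\Tr G\log G$ for positive operators $G$, this gives
\[
S(A)_{\tau_\nu}\le S\big((1-\nu)\psi_A+\nu P\chi_AP\big)+S\big(\nu P^\perp\chi_AP^\perp\big)
=S(A)_\psi+a\,\nu\log\frac1\nu+O(\nu).
\]
Here we used that $\psi_A$ is invertible on the range of $P$. The analogous bound holds for $B$. Taking the trivial extension of $\tau_\nu$, we get
\[
\Esq(\tau_\nu)\le\tfrac12I(A;B)_{\tau_\nu}\le S(A)_\psi+\tfrac12(a+b-1)\,\nu\log\frac1\nu+O(\nu).
\]

Let $p$ be the weight of $\psi$, and put $\rho_\nu=\rho+p\nu(\chi-\psi)$. This state is obtained by replacing $\psi$ with $\tau_\nu$ in the optimal decomposition. By convexity,
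\[
\Esq(\rho_\nu)\le E_F(\rho)+\tfrac p2(a+b-1)\,\nu\log\frac1\nu+O(\nu).
\]
Since $\chi\in\supp\rho$, the operator $\rho_{-s}$ is a state for some fixed $s>0$. We have $\rho=\frac{s}{s+\nu}\rho_\nu+\frac{\nu}{s+\nu}\rho_{-s}$, so convexity also gives
\[
E_F(\rho)=\Esq(\rho)\le\Esq(\rho_\nu)+\frac\nu s\log d .
\]
Combining the last two displays and letting $\nu\to0$ yields $a+b-1\ge0$. This is \eqref{eq:support}, because
\[
P^\perp\otimes I+I\otimes P'^\perp-I=P^\perp\otimes P'^\perp-P\otimes P'. \qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thm:generic}}

Suppose that $\Esq(\rho)=E_C(\rho)$. Then $\Esq(\rho)=E_F(\rho)$ by Theorem \ref{thm:main}. Since $\rho$ is entangled, an optimal decomposition contains a vector $\psi$ of Schmidt rank $r\ge2$.

The vectors in the range of $P\otimes P'$ that are orthogonal to $\psi$ form a space of dimension $r^2-1\ge3$. The support of $\rho$ has codimension at most two, so it contains a non-zero vector $\chi$ from this space. For this $\chi$ the left side of \eqref{eq:support} is positive and the right side is zero, a contradiction. The theorem now follows from \eqref{eq:chain}. \hfill$\square$

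\subsection{Proof of Theorem \ref{thm:qubit}}

The implications (a)$\Rightarrow$(b)$\Rightarrow$(c) follow from \eqref{eq:chain}. Under (d), Bob can measure the index $i$ and announce it. Entanglement concentration \cite{bbps} then yields the average entanglement of the pure components, which is at least $E_F(\rho)$. So (d) implies (a).

Assume (c). Then $\Esq(\rho)=E_F(\rho)$ by Theorem \ref{thm:main}. Take an optimal decomposition $\rho=\sum_jp_j\psi_j$ with all $p_j>0$. If $\psi_j$ is entangled, its marginal on the qubit $A$ has full rank, so the right side of \eqref{eq:support} vanishes. Let $P'_j$ project onto the support of its marginal on $B$. Applying \eqref{eq:support} to the vector $\psi_k-c_{jk}\psi_j$, where $c_{jk}=\langle\psi_j|\psi_k\rangle$, we find
\begin{equation}\label{eq:flag}
(I\otimes P'_j)\,\psi_k=c_{jk}\,\psi_j\qquad\text{for all }k .
\end{equation}

If $\psi_k$ is a product vector, so is the left side of \eqref{eq:flag}, and both sides must vanish. Thus the product members lie in $A\otimes B_0$, where $B_0$ is the orthogonal complement of the ranges of the projectors $P_j'$. Their mixture is the separable part in (d).

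Now identify each entangled $\psi_j$ with its coefficient matrix $X_j:\mathbb C^2\to B$, and put $\beta_j=X_j^\dagger X_j$. Equation \eqref{eq:flag} reads $P'_jX_k=c_{jk}X_j$, so $X_j^\dagger X_k=c_{jk}\beta_j$. Exchanging $j$ and $k$ and taking adjoints gives $X_j^\dagger X_k=c_{jk}\beta_k$. Hence members with $\beta_j\ne\beta_k$ satisfy $X_j^\dagger X_k=0$, which means that their supports on $B$ are orthogonal.

Finally, consider the members with a common value $\beta$. By sesquilinearity, any $X,X'$ in their span satisfy $X^\dagger X'=\Tr(X^\dagger X')\,\beta$. So orthogonal vectors in this span have orthogonal supports on $B$. Diagonalizing the mixture of these members, for each $\beta$, gives the pure components in (d). \hfill$\square$

\section{Distributed Simulation of Joint Measurements}\label{sec:meas}

We now return to the setting of \cite{ahp}. We drop the assumption of a separable decomposition and let Alice and Bob consume entanglement.

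\subsection{Problem Formulation}

Let the source be $\rho_A\otimes\rho_B$, with both factors of full rank. Let $\Psi=\Psi_{R_AA}\otimes\Psi_{R_BB}$ be the product of their canonical purifications. A POVM $M=\{\Lambda_z\}$ on $AB$ produces the state
\[
\sigma=\sum_zp_z\,\sigma_z\otimes\proj z,\qquad p_z\sigma_z=\Tr_{AB}\{\Lambda_z\Psi\},
\]
where each $\sigma_z$ is a state on $R_AR_B$.

\begin{definition}
In an $(n,E)$ protocol, Alice and Bob share $\lceil nE\rceil$ ebits, and all three parties share unlimited randomness. Alice and Bob each measure their $n$ source systems together with their halves of the ebits. They send classical messages of any length to Eve, who outputs a sequence $z^n$. The rate $E$ is \emph{achievable} if there are such protocols for which the trace distance between $\sigma^{\otimes n}$ and the joint state of the references and Eve's output tends to zero. Let $E^*(M)$ be the infimum of the achievable rates, with $\inf\emptyset=\infty$.
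\end{definition}

Once its outcome is announced, the measurement leaves the holders of the references with the state
\[
\hat\sigma=\sum_zp_z\,\sigma_z\otimes\proj z_{Z_A}\otimes\proj z_{Z_B},
\]
which we regard as bipartite across $R_AZ_A:R_BZ_B$. The entanglement delivered by the measurement is $E_D(\hat\sigma)$, and the key delivered is $K_D(\hat\sigma)$.

\subsection{Outer Bound}

Call an element $\Lambda_z$ \emph{entangled} if it is not a sum of products of positive operators.

\begin{theorem}\label{thm:meas}
If $M$ has an entangled element whose kernel has dimension at most two, then
\[
E^*(M)\ge E_C(\hat\sigma)>\Esq(\hat\sigma)\ge K_D(\hat\sigma)\ge E_D(\hat\sigma).
\]
For two qubits, this holds whenever $M$ has an entangled element of rank at least two.
\end{theorem}

\begin{proof}
Alice and Bob can prepare $\Psi^{\otimes n}$ locally, run the protocol with Bob acting as Eve, and both record the output. This prepares $\hat\sigma^{\otimes n}$ by LOCC with vanishing error. Hence $E^*(M)\ge E_C(\hat\sigma)$.

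The operator $p_z\sigma_z$ is the transpose of $\sqrt{\rho_A\otimes\rho_B}\,\Lambda_z\sqrt{\rho_A\otimes\rho_B}$ in a product basis. It therefore has the same rank as $\Lambda_z$, and it is entangled exactly when $\Lambda_z$ is. By Theorem \ref{thm:generic}, $\Esq(\sigma_z)<E_F(\sigma_z)$ for at least one $z$. Convexity of $\Esq$, and monotonicity of $E_F$ under the local measurement of $Z_A$, give
\[
\Esq(\hat\sigma)\le\sum_zp_z\Esq(\sigma_z)<\sum_zp_zE_F(\sigma_z)\le E_F(\hat\sigma).
\]
Theorem \ref{thm:main} now yields $\Esq(\hat\sigma)<E_C(\hat\sigma)$. The remaining inequalities are in \eqref{eq:chain}.
\end{proof}

The proof applies unchanged if Alice and Bob are allowed interactive classical communication.

\begin{example}
Let $\rho_A=\rho_B=I/2$ and $\Lambda_z=(1-q)\Phi_z+qI/4$, where $\Phi_z$ ranges over the Bell states.

For $q=0$, Alice and Bob each perform a Bell measurement on their source qubit and their half of one ebit, and Eve combines the two labels. One ebit is spent and one is delivered.

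For $q=2/3$, they measure the same randomly chosen Pauli observable. Eve outputs at random one of the two Bell labels consistent with the product of their results. No entanglement is spent or delivered. Adding noise at Eve covers all larger $q$.

For every $0<q<2/3$, the elements are entangled and have full rank. By Theorem \ref{thm:meas}, the cost then strictly exceeds the yield.
\end{example}

\section{Conclusion}\label{sec:concl}

We have shown that the squashed-entanglement converse is tight for the entanglement cost only when a single-copy decomposition already attains it. As a result, almost every entangled state is irreversible, and the reversible states are completely classified when one party holds a qubit. The equality of cost and yield in Winter's theorem fails for the entanglement used in simulating noisy non-separable measurements.

Several questions remain open. Our proof uses compactness and gives no explicit value for the gap. The reversible states of low rank are not classified when both local dimensions exceed two. Finally, we do not know whether the auxiliary register in $\Esq$ admits a general dimension bound.

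\appendices
\section{Proof of Lemmas}

\subsection{Proof of Lemma \ref{lem:measure}}

We measure $Q_1,\dots,Q_k$ in order, with outcomes $Y_1,\dots,Y_k$. Fix a basis $G_1,\dots,G_{d^2}$ of Hermitian operators on $Z$ that is orthonormal for the Hilbert--Schmidt inner product. Then $\|G_a\|_\infty\le1$ and $\|G_a\|_1\le\sqrt d$.

At step $r$, let $\omega^x$ be the state conditioned on the value $x$ of $(J,Y_{<r})$, and write
\[
\Delta^x=\omega^x_{ZQ_r}-\omega^x_Z\otimes\omega^x_{Q_r}=\sum_aG_a\otimes\Delta_a .
\]
Choose $a$ to maximize $\|\Delta_a\|_1$, and measure $Q_r$ in an eigenbasis of $\Delta_a$. If $\mathcal M$ denotes this measurement, then
\[
\|(\mathrm{id}\otimes\mathcal M)\Delta^x\|_1\ge\|\mathcal M(\Delta_a)\|_1=\|\Delta_a\|_1\ge d^{-5/2}\|\Delta^x\|_1 .
\]
By Pinsker's inequality,
\[
I(Z;Y_r|JY_{<r})\ge\tfrac12d^{-5}\,\mathbb E\|\Delta^x\|_1^2 .
\]
The left sides sum over $r$ to $I(Z;Y|J)\le\log d$. Hence, for some $r$,
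\[
\tfrac12\,\mathbb E\|\Delta^x\|_1\le t_k:=\min\Big\{1,\sqrt{\frac{d^5\log d}{2k}}\Big\}.
\]
For this $r$, apply \eqref{eq:afw} to the state of $ZQ_rJY_{<r}$ and to its version in which $Z$ and $Q_r$ are independent given $(J,Y_{<r})$. We obtain
\[
I(Z;Q_r|JY_{<r})\le\gamma_k:=2t_k\log d+(1+t_k)\,h_2\Big(\frac{t_k}{1+t_k}\Big).
\]
It follows that
\[
I(Z;Y|J)\ge I(Z;Y_{<r}|J)=I(Z;Q_rY_{<r}|J)-I(Z;Q_r|JY_{<r})\ge I(Z;Q_r|J)-\gamma_k .
\]
For each value of $J$, the adaptively chosen bases together form an orthonormal basis of $Q_1\cdots Q_k$. \hfill$\square$

\subsection{Proof of Lemma \ref{lem:markov}}

\noindent\textbf{Step 1: The exact case}\\
Suppose that $I(A;B'|B)=I(B;A'|A)=0$. The first equality gives
\[
B=\bigoplus_kB^L_k\otimes B^R_k,\qquad \phi_{ABB'}=\bigoplus_kq_k\,\tau^k_{AB_k^L}\otimes\theta^k_{B_k^RB'} .
\]
Purifications agree up to isometries on the supports of the purifying systems. So we may take $A'=KCD$ and
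\[
|\phi\rangle=\sum_k\sqrt{q_k}\,|k\rangle_K\,|\tau^k\rangle_{AB^L_kC}\,|\theta^k\rangle_{B^R_kB'D}.
\]
Measure $K$ and discard $D$. Data processing and the chain rule give
\[
0=I(B;A'|A)\ge I(B;KC|A)\ge I(B;C|AK)\ge\sum_kq_k\,I(B^L_k;C|A)_{\tau^k}.
\]
For the pure tripartite state $\tau^k$ we have $I(B^L_k;C|A)=2S(B^L_k)-I(A;B^L_k)$. Thus $S(B^L_k)=\frac12I(A;B^L_k)$ whenever $q_k>0$.

The entanglement of formation is convex, is at most either marginal entropy, and does not increase when a local ancilla is added. Therefore
\[
E_F(\phi_{AB})\le\sum_kq_k\,S(B^L_k)_{\tau^k}=\frac12\sum_kq_k\,I(A;B^L_k)_{\tau^k}\le\frac12I(A;B)_\phi .
\]
The last inequality holds because $k$ can be read from $B$.

\medskip
\noindent\textbf{Step 2: Reduction to the exact case}\\
Suppose that the lemma fails for some $\epsilon>0$. Then there is a sequence of pure states $\phi$, whose index we suppress, such that
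\begin{equation}\label{eq:bad}
E_F(\phi_{AB})>\tfrac12I(A;B)_\phi+\epsilon
\end{equation}
while both conditional mutual informations tend to zero. By \eqref{eq:dual}, $I(A;B'|A')\to0$ and $I(B;A'|B')\to0$. The recovery theorem gives channels $\mathcal R_1:A'\to A'B'$ and $\mathcal R_2:B'\to A'B'$ with
\[
\|\mathcal R_1(\phi_{AA'})-\phi_{AA'B'}\|_1\to0,\qquad
\|\mathcal R_2(\phi_{BB'})-\phi_{BA'B'}\|_1\to0 .
\]

Let $\psi_{ABR}$ purify $\phi_{AB}$, with $\dim R=d$. There are channels $\mathcal U:R\to A'B'$ and $\mathcal V:A'B'\to R$ with $\mathcal U(\psi)=\phi$ and $\mathcal V(\phi)=\psi$. Define
\[
\mathcal N=\big[(\mathcal V\circ\mathcal R_1)\otimes(\mathcal V\circ\mathcal R_2)\big]\circ\mathcal U:\;R\to R_1R_2 ,
\]
where $R_1$ and $R_2$ are copies of $R$. The $AR_1$ marginal of $\mathcal N(\psi)$ approaches $\psi_{AR}$, and its $BR_2$ marginal approaches $\psi_{BR}$.

Both $\psi$ and $\mathcal N$ involve only spaces of fixed dimension, so they converge along a subsequence. In the limit the two pairs of marginals are equal. Dilate the limiting channel to an isometry $R\to R_1R_2G$, apply it to the limiting $\psi$, and put $A''=R_1G$ and $B''=R_2$. In the resulting pure state,
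\[
I(A;A''B'')=I(A;R)_\psi=I(A;R_1)\le I(A;A''),\qquad
I(B;A''B'')=I(B;R)_\psi=I(B;B'').
\]
Hence $I(A;B''|A'')=I(B;A''|B'')=0$. By \eqref{eq:dual} and Step 1, $E_F(\psi_{AB})\le\frac12I(A;B)_\psi$. Both sides are continuous in the state of $AB$, so this contradicts \eqref{eq:bad}. \hfill$\square$

\end{document}
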